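\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\newtheorem*{con}{Conventions}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Prob}{Prob}

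\title[Adjoint Wronskians and the sharp dimension estimate]
{Adjoint Wronskians. Application to the sharp dimension estimate under nonnegative Ricci curvature.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
Let $M$ be a complete K\"ahler manifold of dimension $n$ with nonnegative Ricci curvature. We bound the total vanishing order, at a general point, of a space of holomorphic functions or pluricanonical forms on $M$ by the growth of its Wronskian. We apply this bound to $n$-forms attached to the interior lattice points of a Newton polytope of jets, and obtain a lattice point inequality which is an equality on $\C^n$.

We deduce Yau's Euclidean dimension comparison under a Ricci bound alone, in all degrees beyond a threshold linear in the dimension. There is an absolute constant $C_0$ such that, for every integer $d\geq C_0n$, the holomorphic functions on $M$ of growth at most $d$ form a space of dimension at most $\binom{n+d}{n}$, with equality only for flat $\C^n$. No assumption is made on the volume growth. We also show, in every degree $d\ge1$, that $M$ is flat as soon as these functions separate $d$-jets at one point.
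\end{abstract}

\maketitle

\section*{Introduction}

By Liouville's theorem, an entire function of polynomial growth on $\C^n$ is a polynomial. On a complete K\"ahler manifold $M$ of dimension $n$, with $r$ the distance to a base point, the natural substitute for the polynomials of degree at most $d$ is therefore
\[
\OO_d(M)\coloneqq\{f \text{ holomorphic on } M \mid |f|\leq C_f(1+r)^d\}.
\]
In connection with the uniformization problem, Yau conjectured that nonnegative bisectional curvature forces
\begin{equation}\label{eq:yau}
\dim \OO_d(M)\leq \dim\OO_d(\C^n)=\binom{n+d}{n}
\end{equation}
for all integers $d\geq1$, with equality only for flat $\C^n$. Ni \cite{Ni} proved this for manifolds of maximal volume growth, and Chen, Fu, Yin and Zhu \cite{CFYZ} proved it in general. Liu \cite{Liu16} then weakened the hypothesis to nonnegative holomorphic sectional curvature. These proofs rest on one fact:
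\begin{center}
a non-zero element of $\OO_d(M)$ vanishes to order at most $d$ at every point.
\end{center}

This fact is false if only the Ricci curvature is nonnegative. For Stenzel's Ricci-flat metric on the affine quadric \cite{Ste}, the affine functions have growth $\frac{n}{n-1}$, while the equation of a tangent hyperplane vanishes to order $2$. One can still view holomorphic functions as harmonic functions. This shows that $\OO_d(M)$ is finite dimensional \cite{CM}, and it gives \eqref{eq:yau} with its equality case for $d=1$ \cite{LT,Li,CCM}. It cannot go much further: the Euclidean comparison for harmonic functions was recently shown to fail at integer degrees, and even at all large ones \cite{OAI}.

Under nonnegative Ricci curvature, Liu \cite{Liu21} obtained a bound of order $d^n$ for manifolds of maximal volume growth, and asked for a bound $C(n)d^n$ in general. Wang \cite{Wang} proved such a bound in 2026. To our knowledge this is the best estimate in the literature, and it leaves the sharp comparison open:
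\begin{center}
Does \eqref{eq:yau} hold when $M$ has nonnegative Ricci curvature?
\end{center}
Our first result (Theorem~\ref{thm:main} in Section~\ref{sse:main}) gives a positive answer, with rigidity, in all but $O(n)$ degrees.

\begin{theorem*}[Main Theorem I]
There is an absolute constant $C_0$ with the following property. Let $M$ be a complete K\"ahler manifold of dimension $n$ with nonnegative Ricci curvature, and let $d\geq C_0n$ be an integer. Then
\[
\dim\OO_d(M)\leq\binom{n+d}{n},
\]
and equality holds if and only if $M$ is holomorphically isometric to $\C^n$.
\end{theorem*}

We do not settle the degrees $2\leq d<C_0n$, and we have not computed $C_0$. The equality case comes from our second result (Theorem~\ref{thm:jets} in Section~\ref{sse:rigidity}), which has no restriction on the degree.

\begin{theorem*}[Main Theorem II]
Let $M$ be a complete K\"ahler manifold of dimension $n$ with nonnegative Ricci curvature. If $\OO_d(M)$ separates $d$-jets at one point, for one integer $d\geq1$, then $M$ is holomorphically isometric to $\C^n$.
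\end{theorem*}

The closest earlier argument is in the compact setting. Lyu and Zhang \cite{LZ} bound the Hilbert function of a Fano manifold with semistable tangent bundle by that of projective space. They take determinants in the jet filtration, which controls the \emph{average} vanishing order at a general point. Our first step is a non-compact counterpart of their inequality, with the Bochner formula in place of semistability. It shows that the average vanishing order of $\OO_d(M)$ is at most $d$.

In contrast with the compact case, this falls short of \eqref{eq:yau}. The average on $\C^n$ is $d-\frac{d}{n+1}$, because many polynomials have degree smaller than $d$, and on $M$ we know of no functions of smaller growth. We replace them by holomorphic $n$-forms. Each interior lattice point of a dilate of the Newton polytope of $\OO_d(M)$ yields such a form, with controlled growth. The Wronskian of these forms then gives a lattice point inequality. The last step is to show that, once $d/n$ is large, the standard simplex is the only large enough polytope compatible with our two inequalities.

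\subsubsection*{Organization of the paper.}\mbox{}

Section~\ref{se:wronskians} introduces a degree on tensors, proves the Wronskian inequality, and describes the Newton polytope at a general point.

Section~\ref{se:adjoint} constructs the adjoint forms and derives the lattice point inequality.

Section~\ref{se:lattice} extracts the consequences of this inequality. It uses only convexity and elementary probability, and it is the only place where $d/n$ has to be large.

Section~\ref{se:applications} proves the two Main Theorems.

Appendix~\ref{app:degree} constructs the degree, and Appendix~\ref{app:shift} proves a counting lemma stated in Section~\ref{se:lattice}.

\begin{con}
Throughout, $M$ is a connected complete K\"ahler manifold of dimension $n\geq1$ with nonnegative Ricci curvature. We assume it non-compact, as otherwise $\OO_d(M)=\C$. The set $\N$ contains $0$. We write $e_1,\dots,e_n$ for the standard basis of $\R^n$ and $\one=(1,\dots,1)$. For $x\in\R_+^n$ we put $|x|=x_1+\dots+x_n$, while $\|\cdot\|$ is the Euclidean norm. Finally, $a_+=\max(a,0)$.
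\end{con}

\section{Wronskians of holomorphic tensors}\label{se:wronskians}

\subsection{Moderate tensors and their degree}

A \emph{tensor of weight $w$} is a meromorphic section of $\Omega_M^{\otimes w}$. Sections of bundles built from $\Omega_M$ by tensor, symmetric and exterior powers are regarded as tensors. A holomorphic tensor $\tau$ has \emph{polynomial growth} if $|\tau|\leq C(1+r)^C$ for some $C$.

\begin{definition}[Moderate tensors]
A tensor $\rho$ is \emph{moderate} if there is a non-zero holomorphic tensor $\tau$ of polynomial growth such that $\rho\otimes\tau$ is holomorphic of polynomial growth.
\end{definition}

Moderate tensors are stable under sums, tensor products and permutations of the factors. If $\rho\neq0$ and $\rho\otimes\rho'$ are moderate, then so is $\rho'$. In particular the moderate functions form a field, denoted by $\KK$. The analysis that we need is contained in the next statement, proved in Appendix~\ref{app:degree}. Its third item is a version of Nevanlinna's lemma on the logarithmic derivative.

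\begin{proposition}\label{prop:degree}
One can attach to each non-zero moderate tensor $\rho$ a real number $\deg\rho$, unchanged by permutations of the factors and by non-zero scalars, so that the following holds with $\deg0=-\infty$.
\begin{enumerate}[(i)]
\item $\deg(\rho\otimes\rho')=\deg\rho+\deg\rho'$, and $\deg(\rho+\rho')\leq\max(\deg\rho,\deg\rho')$ for tensors of equal weight.
\item $\deg f\leq d$ for $f\in\OO_d(M)$.
\item For $h\in\KK$, the form $\dd h$ is moderate and $\deg \dd h\leq\deg h-1$.
\item If $\rho\neq0$ is moderate and holomorphic, then $\deg\rho\geq0$.
\end{enumerate}
\end{proposition}

\subsection{The Wronskian inequality}

Let $L=K_M^{\otimes m}$ with $m\geq0$, and let $V\subset H^0(M,L)$ have finite dimension $N\geq1$. For $x\in M$, let $F^j_x\subset V$ be the space of sections vanishing to order at least $j$ at $x$. We say that $x$ is \emph{general for $V$} if every $\dim F_x^j$ is minimal. This holds outside a proper analytic subset. At such a point, put
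\[
q_j=\dim F_x^j/F_x^{j+1},\qquad w(V)=\sum_j jq_j .
\]

The following is our counterpart of the jet filtration bound of \cite{LZ}. Its proof glues generalized Wronskians into a global section twisted by $L^N$. For this technique, with values in jet differentials, see \cite{Ete}.

\begin{proposition}\label{prop:wronskian}
If $\tau_1,\dots,\tau_N$ is a basis of $V$ made of moderate tensors, then
\[
w(V)\leq\deg\tau_1+\dots+\deg\tau_N .
\]
\end{proposition}

\begin{proof}
At a general point, taking leading terms embeds $F_x^j/F_x^{j+1}$ in $S^j\Omega_{M,x}\otimes L_x$. Passing to determinants gives an injective map
\[
\Lambda^NV\longrightarrow\bigotimes_j\Lambda^{q_j}(S^j\Omega_{M,x})\otimes L_x^{N}.
\]
Let $W(x)$ be the image of $\tau_1\wedge\dots\wedge\tau_N$. Choose local coordinates and a local frame of $L$, in which $\tau_i$ is represented by a function $h_i$. The components of $W$ are then the generalized Wronskians
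\begin{equation}\label{eq:components}
\det\Big(\frac{\partial^\alpha h_i}{\alpha!}\Big)_{\alpha\in\mathcal U,\ 1\leq i\leq N},
\end{equation}
where $\mathcal U\subset\N^n$ runs over the sets having $q_j$ elements of length $j$ for each $j$. Indeed, in a basis adapted to the filtration at $x$, the matrix in \eqref{eq:components} is block triangular at $x$, and its diagonal blocks are read off from the leading terms. By \eqref{eq:components}, $W$ extends to a non-zero holomorphic tensor on $M$.

We now estimate its degree. Let $k$ be maximal such that some $z_1,\dots,z_k\in\KK^*$ satisfy
\[
\Theta\coloneqq\dd\log z_1\wedge\dots\wedge \dd\log z_k\neq0 .
\]
If $k=0$, then $N=1$ and the statement is Proposition~\ref{prop:degree}(iv). Assume $k\geq1$. Every such $\Theta$ has degree at most $-k$. Given $\eta>0$, we may thus choose the $z_i$ so that $\deg\Theta$ is within $\eta$ of its supremum.

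For $h\in\KK^*$, write $\dd h=\sum_i(D_ih)\,\dd\log z_i$. The form $(D_ih/h)\Theta$ is obtained from $\Theta$ by substituting $h$ for $z_i$. Hence
\[
D_ih\in\KK,\qquad \deg D_ih\leq\deg h+\eta .
\]
Near a suitable point, complete $\log z_1,\dots,\log z_k$ into a coordinate system, and take $\tau_1$ as a frame. The functions $h_i=\tau_i/\tau_1$ lie in $\KK$. They depend only on the first $k$ coordinates, and the corresponding partial derivatives are the $D_i$. So each determinant \eqref{eq:components} lies in $\KK$ and has degree at most $\sum_i\deg h_i+\eta w(V)$. In $W$, a non-zero determinant multiplies $\tau_1^N$ and a constant combination of tensor products of $w(V)$ forms $\dd\log z_i$, each of degree at most $-1$. Therefore $W$ is moderate and
\[
0\leq\deg W\leq\sum_i\deg\tau_i-(1-\eta)w(V).
\]
It remains to let $\eta\to0$.
\end{proof}

\subsection{The Newton polytope at a general point}\label{sse:newton}

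Fix coordinates $z_1,\dots,z_n$ centered at $x$. Given a non-zero local section of $L$, take the homogeneous part of lowest degree of its Taylor series, and in it the lexicographically largest monomial $z^\alpha$. We call $\alpha$ the \emph{exponent} of the section. It depends on the coordinates only through their differentials at $x$. The exponents of $V$ form a set $\Gamma(V)\subset\N^n$ with $\dim V$ elements. If $x$ is general for $V$, then
\[
\sum_{\alpha\in\Gamma(V)}|\alpha|=w(V).
\]

\begin{definition}[Dominance order]
For $a,b\in\R^n$, write $a\preceq b$ if
\[
a_j+\dots+a_n\leq b_j+\dots+b_n\qquad\text{for all }1\leq j\leq n .
\]
\end{definition}

The next lemma is a form of the Borel-fixed property of generic initial spaces. Compare with the results of Fulger and Lozovanu \cite{FL} on infinitesimal Newton--Okounkov bodies.

\begin{lemma}\label{lemma:borel}
Suppose that $x$ is general for $V$ and that the coordinates are generic. Then $\Gamma(V)$ is stable under decreasing a positive coordinate by one. If $b$ lies in the convex hull $P$ of $\Gamma(V)$, and if $a\in\R_+^n$ satisfies $a\preceq b$, then $a\in P$.
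\end{lemma}

\begin{proof}
Let $U_j$ be the space of leading forms of degree $j$. Near $x$, the spaces $F^j_y$ form a holomorphic vector bundle. So any $p\in U_j$ comes from a holomorphic family of elements of $V$ of the form $p_y(z-y)+O(\|z-y\|^{j+1})$, with $p_0=p$. Differentiating with respect to $y_i$ at $y=0$ shows that $\partial_ip\in U_{j-1}$. This gives the first assertion.

By Galligo's theorem \cite[Section 15.9]{Eis}, in characteristic zero the initial monomials of a space of forms in generic coordinates are stable under replacing a factor $z_j$ by $z_{j-1}$. Put $e_0=0$. It follows that each linear map $b\mapsto b-b_j(e_j-e_{j-1})$ preserves $\Gamma(V)$, hence $P$. By convexity, $b-s(e_j-e_{j-1})\in P$ for $b\in P$ and $0\leq s\leq b_j$. This move lowers $b_j+\dots+b_n$ by $s$ and leaves the other tail sums unchanged. Performing it for $j=n,n-1,\dots,1$ leads from $b$ to $a$.
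\end{proof}

We will often use the elementary identity
\begin{equation}\label{eq:riesz}
\sum_{\alpha\in\N^k}(j-|\alpha|)_+=\binom{k+j}{k+1}\qquad(j,k\in\N).
\end{equation}

\begin{lemma}\label{lemma:rank}
Let $V\subset\OO_d(M)$ be finite dimensional, with $1\in V$, where $d\geq1$ is an integer. Then $w(V)\leq d(\dim V-1)$. If $\dim V\geq\binom{n+d}{n}$, then $V$ separates $1$-jets at a general point.
\end{lemma}

\begin{proof}
The first claim follows from Proposition~\ref{prop:wronskian}, since $\deg1=0$. If $V$ does not separate $1$-jets, then some $e_i$ is missing from $\Gamma(V)$, so $\Gamma(V)\subset\{\alpha_i=0\}$ by Lemma~\ref{lemma:borel}. Using \eqref{eq:riesz} with $k=n-1$, we get
\[
\dim V+d\leq\sum_{\alpha\in\Gamma(V)}(d+1-|\alpha|)\leq\binom{n+d}{n}.\qedhere
\]
\end{proof}

\section{Adjoint forms}\label{se:adjoint}

In this section, $V\subset\OO_d(M)$ is finite dimensional, contains $1$, and separates $1$-jets at a general point. We first produce $n$-forms from the Newton polytope of $V$, and then apply Proposition~\ref{prop:wronskian} to them.

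\subsection{Construction of adjoint forms}

Let $V^k\subset\OO_{kd}(M)$ be the span of the products of $k$ elements of $V$. By Lemma~\ref{lemma:rank}, at least half of its exponents have length at most $2kd$, so $\dim V^k=O(k^n)$. Hence the Zariski closure of the image of the map from $M$ to projective space defined by $V$ has dimension exactly $n$.

Let $X$ be a projective resolution of this closure, and let $H$ be the pull-back of the hyperplane corresponding to $1\in V$. We choose $X$ so that $H$ has simple normal crossing support. Then $V$ generates $\OO_X(H)$, the divisor $H$ is big, and $\C(X)\subset\KK$. For rational $\lambda>0$, consider the space of rational $n$-forms
\[
\mathcal E_\lambda=H^0(X,K_X+\lceil\lambda H\rceil).
\]
The meromorphic map $M\dashrightarrow X$ is holomorphic outside a set of codimension two, with values in $X\setminus H$. Thus $\mathcal E_\lambda$ pulls back injectively to a space of moderate holomorphic $n$-forms on $M$.

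\begin{lemma}\label{lemma:adjdegree}
Every $\omega\in\mathcal E_\lambda$ satisfies $\deg\omega\leq\lambda d-n$.
\end{lemma}

\begin{proof}
The function $-\deg$ is a valuation on $\C(X)$, so it has a center on $X$. Let $q$ be a closed point in the closure of this center. Functions regular at $q$ have degree at most $0$. Choose regular parameters $\zeta_i$ at $q$ such that $H$ is defined by $\prod\zeta_i^{h_i}$. Some $f\in V$ equals $\prod\zeta_i^{-h_i}$ up to a unit, so $-\sum h_i\deg\zeta_i\leq d$. Now write
\[
\omega=g\prod_i\zeta_i^{1-\lceil\lambda h_i\rceil}\;\dd\log\zeta_1\wedge\dots\wedge \dd\log\zeta_n
\]
with $g$ regular at $q$. As $1-\lceil\lambda h_i\rceil>-\lambda h_i$ and $\deg\zeta_i\leq0$, we obtain $\deg\omega\leq-\lambda\sum h_i\deg\zeta_i-n\leq\lambda d-n$.
\end{proof}

Fix a point $x\in M$ which is general for $V$ and for the countably many spaces $\mathcal E_\lambda$, and at which $M\dashrightarrow X$ is a local isomorphism. Fix generic coordinates $z_1,\dots,z_n\in V$ centered at $x$. Let $\Gamma=\Gamma(V)$, and let $P$ be its convex hull. It contains $0,e_1,\dots,e_n$.

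\begin{definition}[Gauges]
A \emph{gauge} is a convex, positively homogeneous function $\R_+^n\to\R_+$ which is positive away from $0$ and nondecreasing for $\preceq$. The \emph{gauge of $V$} is
\[
\psi(a)=d\cdot\inf\{\lambda>0\mid a\in\lambda P\}.
\]
\end{definition}

By Lemma~\ref{lemma:borel}, $\psi$ is indeed a gauge, and $P=\{\psi\leq d\}$.

On a toric variety, interior lattice points give sections of the adjoint bundle. We transport this classical fact to $X$ with two standard tools: a toric degeneration, as in \cite{And}, and extension from the central fibre. For related results on jets of adjoint bundles, see \cite{KL}.

\begin{proposition}\label{prop:extension}
If $\beta\in\N^n$ and $\psi(\beta+\one)<\lambda d$, then $\beta$ is the exponent of some element of $\mathcal E_\lambda$.
\end{proposition}

\begin{proof}
Choose a basis $(f_\alpha)_{\alpha\in\Gamma}$ of $V$ such that $f_\alpha$ has exponent $\alpha$, with coefficient $1$, and $f_0=1$. Choose positive integers $w_1,\dots,w_n$ which induce our ordering of monomials up to a large degree. More precisely, for $\gamma\in\Gamma\cup\{\beta\}$, we require that a series has exponent $\gamma$ if and only if $z^\gamma$ is its unique monomial of lowest $w$-weight. One can take $w_i$ proportional to $1-\varepsilon^i$, for a small rational $\varepsilon>0$.

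Let $t$ be the coordinate on $\mathbb A^1$. The monomial valuation with weights $(w,1)$ in the coordinates $(z,t)$ at $(x,0)$ defines a prime divisor $E$ over $X\times\mathbb A^1$. The functions $u_i=t^{-w_i}z_i$ and $t$ are coordinates at a general point of $E$. The functions $g_\alpha=t^{-w\cdot\alpha}f_\alpha$ restrict to $u^\alpha$ on $E$.

Take a projective birational morphism $\mathcal Y\to X\times\mathbb A^1$, which is an isomorphism over $t\neq0$, with the following properties:
\begin{itemize}
\item $\mathcal Y$ is smooth and contains $E$ as a smooth divisor;
\item the $g_\alpha$ generate an invertible sheaf $\OO_{\mathcal Y}(\mathcal H)$;
\item $\mathcal H+E$ has simple normal crossing support.
\end{itemize}
The divisor $\mathcal H$ does not contain $E$, and over $t\neq0$ it is the pull-back of $H$. It is nef and big over $\mathbb A^1$.

The relative Kawamata--Viehweg theorem \cite[Theorem 1-2-3]{KMM} states that $K_{\mathcal Y}+\lceil D\rceil$ has no higher direct images if the $\mathbb Q$-divisor $D$ is relatively nef and big, with fractional part supported on a simple normal crossing divisor. As $\mathbb A^1$ is affine, $H^1(\mathcal Y,K_{\mathcal Y}+\lceil\lambda\mathcal H\rceil)=0$. Hence the residue map
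\begin{equation}\label{eq:residue}
H^0(\mathcal Y,K_{\mathcal Y}+E+\lceil\lambda\mathcal H\rceil)\longrightarrow H^0(E,K_E+\lceil\lambda\mathcal H\rceil|_E)
\end{equation}
is onto.

We claim that $u^\beta\dd u=u^{\beta+\one}\dd\log u_1\wedge\dots\wedge\dd\log u_n$ lies in the target. Let $D$ be a prime divisor of $E$, and let $v=(\ord_Du_i)_i\in\Z^n$. The multiplicity of $\mathcal H|_E$ along $D$ is $h=-\min_{\alpha\in\Gamma}v\cdot\alpha\geq0$. If $v=0$, the form is regular along $D$. Suppose $v\neq0$. The hypothesis places $\beta+\one$ in the interior of $\lambda P$, so
\[
\ord_D(u^\beta\dd u)\geq v\cdot(\beta+\one)-1>-\lambda h-1 .
\]
The order is thus at least $-\lceil\lambda h\rceil$, which proves the claim.

Lift $u^\beta\dd u$ through \eqref{eq:residue}. Over $t\neq0$, the lift is a finite sum
\[
\frac{\dd t}{t}\wedge\sum_{j\in\Z}t^{-j}\omega_j,\qquad\omega_j\in\mathcal E_\lambda .
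\]
Write $\omega_j=\sum_\gamma a_{j,\gamma}z^\gamma\,\dd z$ near $x$. In the coordinates $(u,t)$, the lift is
\[
\Big(\sum_{j,\gamma}a_{j,\gamma}\,t^{\,w\cdot(\gamma+\one)-j}u^\gamma\Big)\frac{\dd t}{t}\wedge \dd u .
\]
The series in parentheses has no negative power of $t$, and it equals $u^\beta$ at $t=0$. Different pairs $(j,\gamma)$ give different monomials. So for $j=w\cdot(\beta+\one)$, the unique monomial of lowest weight in $\omega_j$ is $z^\beta$.
\end{proof}

\subsection{A lattice point inequality}

For a gauge $\psi$ and $s\in\R$, introduce the finite set
\[
B(s)=\{\beta\in\N^n\mid\psi(\beta+\one)\leq s+n\}.
\]

\begin{definition}[Admissible gauges]
A gauge $\psi$ is \emph{admissible} if $\psi(\one)\geq n$ and if, for every real $s\geq0$,
\begin{equation}\label{eq:star}
\frac{s+n}{n+1}\,\#\{\beta\in B(s)\mid\beta_n\geq1\}+\sum_{\beta\in B(s)}(|\beta|-s)_+\leq\sum_{\beta\in\N^n}(s-|\beta|)_+ .
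\end{equation}
\end{definition}

For $\psi(a)=|a|$ and $s\in\N$, this inequality is an equality.

\begin{theorem}\label{thm:admissible}
The gauge of $V$ is admissible.
\end{theorem}

\begin{proof}
Fix $s>-n$ such that $B=B(s)$ is not empty (otherwise \eqref{eq:star} is trivial). Put $\varphi(\beta)=\psi(\beta+\one)$ and $\mathcal D=\sum_{\beta\in B}(s+n-\varphi(\beta))$. We bound $\mathcal D$ from both sides.

Choose a rational $\lambda>(s+n)/d$, and rationals $\lambda_\beta$ with $\varphi(\beta)/d<\lambda_\beta\leq\lambda$. Proposition~\ref{prop:extension} provides, for each $\beta\in B$, a form in $\mathcal E_{\lambda_\beta}\subset\mathcal E_\lambda$ with exponent $\beta$. These forms are independent. Complete them into a basis of $\mathcal E_\lambda$, and let $B'\supset B$ be the set of exponents of $\mathcal E_\lambda$. Since $x$ is general for $\mathcal E_\lambda$, Proposition~\ref{prop:wronskian} and Lemma~\ref{lemma:adjdegree} give
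\[
\sum_{\beta\in B'}|\beta|\leq\sum_{\beta\in B}(\lambda_\beta d-n)+(\#B'-\#B)(\lambda d-n).
\]
Consequently,
\[
\sum_{\beta\in B}(\lambda-\lambda_\beta)d\leq\sum_{\beta\in B'}(\lambda d-n-|\beta|)\leq\sum_{\beta\in\N^n}(\lambda d-n-|\beta|)_+-\sum_{\beta\in B}(|\beta|+n-\lambda d)_+ .
\]
Letting $\lambda_\beta d\to\varphi(\beta)$ and $\lambda d\to s+n$, we find
\begin{equation}\label{eq:upper}
\mathcal D+\sum_{\beta\in B}(|\beta|-s)_+\leq\sum_{\beta\in\N^n}(s-|\beta|)_+ .
\end{equation}
For $s=\psi(\one)-n$ we have $0\in B$, and \eqref{eq:upper} forces $s\geq0$. Thus $\psi(\one)\geq n$.

For the lower bound, fix $i$. The set $B$ is a disjoint union of segments $\{\gamma+ke_i\mid0\leq k\leq\ell\}$ with $\gamma_i=0$. On such a segment, writing $\varphi_k=\varphi(\gamma+ke_i)$, we have
\[
\sum_{k=0}^{\ell}(s+n-\varphi_k)\geq\sum_{k=0}^{\ell}(\varphi_\ell-\varphi_k)=\sum_{k=0}^{\ell-1}(k+1)(\varphi_{k+1}-\varphi_k).
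\]
All the differences are nonnegative. Moreover $\beta+e_n\in B$ implies $\beta+e_i\in B$, because $e_i\preceq e_n$. With $B^-=\{\beta\in\N^n\mid\beta+e_n\in B\}\subset B$, it follows that
\[
\mathcal D\geq\sum_{\beta\in B^-}(\beta_i+1)\big(\varphi(\beta+e_i)-\varphi(\beta)\big).
\]
If $y$ is a subgradient of $\psi$ at $\beta+\one$, then $\varphi(\beta+e_i)-\varphi(\beta)\geq y_i$, and $y\cdot(\beta+\one)=\varphi(\beta)$ by homogeneity. Summing over $i$ gives $n\mathcal D\geq\sum_{B^-}\varphi(\beta)$. We also have $\mathcal D\geq\sum_{B^-}(s+n-\varphi(\beta))$. Hence $(n+1)\mathcal D\geq(s+n)\#B^-$, and \eqref{eq:star} follows from \eqref{eq:upper}.
\end{proof}

\section{Lattice points and admissible gauges}\label{se:lattice}

For $j\in\N$, put
\[
S(j)=\{\alpha\in\N^n\mid|\alpha|\leq j\},\qquad N(j)=\#S(j)=\binom{n+j}{n},\qquad N'(j)=\binom{n-1+j}{n-1}.
\]
Thus $N'(j)$ counts the points of length $j$. This section proves the following statement, in which $M$ no longer appears.

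\begin{theorem}\label{thm:lattice}
There is an absolute constant $C_0$ with the following property. Let $d\geq C_0n$ be an integer, and let $\psi$ be an admissible gauge. Suppose that there is a set $A\subset\N^n\cap\{\psi\leq d\}$ with
\[
\#A=N(d),\qquad\sum_{\alpha\in A}|\alpha|\leq dN(d).
\]
Then $\psi(a)\geq|a|$ for all $a\in\R_+^n$.
\end{theorem}

We argue by contradiction, along a sequence of counterexamples $(n,d,\psi,A)$ with
\[
c\coloneqq d/n\longrightarrow\infty .
\]
The dimension $n$ may vary arbitrarily. The symbol $o(\cdot)$ refers to this sequence, and the constants in $O(\cdot)$ are absolute. The product formula for binomial coefficients gives $N'(d)=N(d)/(c+1)$ and, for $k\geq0$,
\begin{equation}\label{eq:binomials}
N(d+k)\leq e^{k/c}N(d),\quad N'(d+k)\leq e^{k/c}N'(d),\quad N'(d-k)\geq\Big(1-\frac kc\Big)N'(d),
\end{equation}
with $k\leq d$ in the last case. Summing over lengths, we deduce that for every integer $k\geq-d$,
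\begin{equation}\label{eq:taylor}
N(d+k)-N(d)\leq N'(d)\Big(k+\frac{k^2}{c}e^{k_+/c}\Big).
\end{equation}

We first show that $A$ almost coincides with $S(d)$. We then count the lattice points under a slightly tilted hyperplane, and compare the two results.

\subsection{Concentration near the simplex}

To use \eqref{eq:star} we must subtract $\one$ from points of a dilate of $\{\psi\leq d\}$. The dominance order allows this at a negligible cost, uniformly in $n$. The precise statement is the following, proved in Appendix~\ref{app:shift}.

\begin{lemma}[Shifting lemma]\label{lemma:shift}
For all $R,\varepsilon>0$ there is $\mu_0$ with the following property. Let $n\geq1$ and $J\geq\mu_0(n+1)$ be integers, and let $v\in\R^n$ satisfy $\|v\|\leq R$ and $-R\leq\sum v_i\leq R$. For $G\subset S(J)$, let $G^v$ be the set of $\beta\in\N^n$ such that
\[
\beta+v\preceq\alpha\quad\text{and}\quad|\beta|\geq|\alpha|-R-1\qquad\text{for some }\alpha\in G .
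\]
Then $\#G^v\geq\#G-\varepsilon N(J)$.
\end{lemma}

We also need a variance bound. Let $\alpha$ be uniform on $S(J)$, and put $\alpha_0=J-|\alpha|$ and $\mu=J/(n+1)$. The variables $\alpha_0,\dots,\alpha_n$ are exchangeable with constant sum. They have mean $\mu$ and variance $\mu(\mu+1)\frac{n}{n+2}$. Hence, for $\mu\geq1$,
\begin{equation}\label{eq:variance}
\Var\Big(\sum_{i=0}^na_i\alpha_i\Big)\leq2\mu^2\sum_{i=0}^na_i^2 .
\end{equation}

\begin{proposition}\label{prop:concentration}
We have $\#(S(d)\setminus A)=\#(A\setminus S(d))=o(N(d))$.
\end{proposition}

\begin{proof}
The two cardinalities agree because $\#A=N(d)$. By the hypothesis on $A$ and \eqref{eq:riesz},
\[
\sum_{\alpha\in A}(|\alpha|-d)_+\leq\sum_{\alpha\in A}(d-|\alpha|)_+\leq\frac{d}{n+1}N(d)\leq cN(d).
\]
Fix $K\geq2$ and $\eta>0$. Put $J=\lfloor d+Kc\rfloor$ and $G=A\cap S(J)$. Then $\#G\geq(1-1/K)N(d)$ and $N(J)\leq e^KN(d)$.

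Let $p$ be the barycenter of $G$, so that $\psi(p)\leq d$. Since $G$ has density at least $e^{-K}/2$ in $S(J)$, the Cauchy--Schwarz inequality and \eqref{eq:variance} give
\[
(J-|p|-\mu)^2+\|p-\mu\one\|^2\leq4e^K\mu^2 .
\]
Moreover $\mu/c$ differs from $1$ by at most $K/(n+1)$, and $\mu\geq c/2$. Hence $v=\one-p/c$ satisfies the hypotheses of Lemma~\ref{lemma:shift}, with $R$ depending only on $K$.

If $\beta\in G^v$, then $\beta+\one\preceq\alpha+p/c$ for some $\alpha\in G$, and so
\[
\psi(\beta+\one)\leq\psi(\alpha)+\psi(p)/c\leq d+n .
\]
Thus $G^v\subset B(d)$. Also $G^v\subset S(J')$ with $J'=\lfloor J+R\rfloor$, and $S(J')$ has only $N'(J')=o(N(d))$ points with $\beta_n=0$.

Let $G_\eta=\{\alpha\in G\mid|\alpha|\geq d+\eta c\}$. Apply Lemma~\ref{lemma:shift} to $G$ and to $G_\eta$, and insert the results in the two terms on the left of \eqref{eq:star}, with $s=d$:
\[
\frac{d}{n+1}\Big(1-\frac1K-o(1)\Big)N(d)+(\eta c-R-1)\big(\#G_\eta-o(N(d))\big)\leq\frac{d}{n+1}N(d).
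\]
So $\#G_\eta\leq(1/(\eta K)+o(1))N(d)$. By \eqref{eq:binomials}, at most $(e^\eta-1)N(d)$ points have length strictly between $d$ and $d+\eta c$. Altogether,
\[
\limsup\frac{\#(A\setminus S(d))}{N(d)}\leq e^\eta-1+\frac1{\eta K}+\frac1K .
\]
Let $K\to\infty$, and then $\eta\to0$.
\end{proof}

\subsection{Lattice points under a tilted hyperplane}

Let $u\in\R^n$ be non-zero, with $\sum u_i=0$. Put
\[
\sigma=c\|u\|,\qquad Q(d)=\{\alpha\in\N^n\mid|\alpha|+u\cdot\alpha\leq d\}.
\]
We count $Q(d)$ with P\'olya's urn. Let $\theta$ be uniform on the simplex $\{\theta\in\R_+^n\mid|\theta|=1\}$. Given $\theta$, draw independent indices $i_1,i_2,\dots$ with law $\theta$. Then $e_{i_1}+\dots+e_{i_j}$ is uniform among the points of length $j$. Put
\[
X_j=u_{i_1}+\dots+u_{i_j},\qquad Y=d\,u\cdot\theta .
\]

Linear forms in $\theta$ have log-concave laws, and $\Var(a\cdot\theta)\leq\|a\|^2/(n(n+1))$, with equality if $\sum a_i=0$. In particular $Y$ is centered, and its standard deviation $\sigma_Y$ lies in $[\sigma/\sqrt2,\sigma]$. We use the following standard facts \cite[Section 5]{LV}. There is an absolute constant $0<\kappa\leq1$ such that every centered log-concave real variable $Z$ of variance $1$ has density at least $\kappa$ on $[-\kappa,\kappa]$, and satisfies $\E e^{\kappa|Z|}\leq2$.

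Given $\theta$, the variable $X_j$ has mean $jY/d$ and variance at most $j\sum\theta_iu_i^2$. With Jensen's inequality, this gives for $d/2\leq j\leq d$:
\begin{equation}\label{eq:moments}
\E X_j=0,\qquad\E X_j^2\leq2\sigma^2,\qquad\E(X_j)_+\geq\frac{\kappa^3\sigma}{6},\qquad\E|X_d-Y|\leq\frac{\sigma}{\sqrt c}.
\end{equation}
For $\lambda=\pm\kappa/(2\sigma)$, we also have
\[
\E[e^{\lambda X_d}\mid\theta]=\Big(\sum_i\theta_ie^{\lambda u_i}\Big)^d\leq\exp\Big(d\sum_i\theta_i(\lambda u_i+\lambda^2u_i^2)\Big).
\]
The last exponent is a linear form in $\theta$, with mean at most $1$ and standard deviation at most $\kappa$. Therefore
\begin{equation}\label{eq:exponential}
\E\exp\big(\kappa|X_d|/(2\sigma)\big)\leq4e .
\end{equation}

\begin{lemma}\label{lemma:tilted}
Suppose that $c\to\infty$ and $\|u\|\to0$. Then, eventually:
\begin{enumerate}[(i)]
\item $\#Q(d)\leq(1+o(1))N(d)$;
\item $\#(S(d)\setminus Q(d))\geq(\kappa^3\sigma/10-1)N'(d)$;
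\item if moreover $\sigma=o(\sqrt c)$, then $\#Q(d)<N(d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\|u\|\leq1/2$. The sequence $j+X_j$ then increases by steps between $1/2$ and $3/2$. Let $\nu$ be the last $j$ with $j+X_j\leq d$. Counting length by length,
\[
\#Q(d)=\E N(\nu),\qquad\#(S(d)\setminus Q(d))=\E\big(N(d)-N(\nu)\big)_+ .
\]
We have $0\leq d-\nu-X_\nu<3/2$ and $|X_\nu-X_d|\leq\|u\|\,|\nu-d|$. It follows that
\[
|\nu-d|\leq2|X_d|+3,\qquad(d-\nu)_+\geq\tfrac23(X_d)_+ .
\]
As $\sigma=o(c)$, the bound \eqref{eq:exponential} gives $\E[(\nu-d)^2e^{|\nu-d|/c}]=O(1+\sigma^2)$. So \eqref{eq:taylor} yields
\begin{align}
\#Q(d)-N(d)&\leq N'(d)\Big(\E(\nu-d)+O\Big(\frac{1+\sigma^2}{c}\Big)\Big),\label{eq:count}\\
\#(S(d)\setminus Q(d))&\geq N'(d)\Big(\E(d-\nu)_+-O\Big(\frac{1+\sigma^2}{c}\Big)\Big).\notag
\end{align}
The first inequality proves (i). The second, with \eqref{eq:moments} and $\sigma^2/c=o(\sigma)$, proves (ii).

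Suppose now that $\sigma=o(\sqrt c)$. By \eqref{eq:count}, it suffices to show that $\E(\nu-d)$ stays below a negative constant. This is where the integrality of $d$ is decisive. Put $\xi=X_\nu-Y$ and $h=\frac14\min(\kappa\sigma_Y,1)$. Then
\[
\E|\xi|\leq\|u\|\,\E|\nu-d|+\sigma/\sqrt c=O(\sigma/\sqrt c)=o(h).
\]
Write $\{\cdot\}$ for the fractional part. The integer $\nu-d$ is at most $-X_\nu$, so
\[
\E(\nu-d)\leq\E\lfloor-Y-\xi\rfloor=o(1)-\E\{-Y-\xi\}.
\]
The points of $[-\kappa\sigma_Y,0]$ with fractional part in $[\frac12,1-h]$ form a set of measure at least $\kappa\sigma_Y/8$. So $\{-Y\}\in[\frac12,1-h]$ with probability at least $\kappa^2/8$. Also $|\xi|<h$ with probability $1-o(1)$. When both events occur, $\{-Y-\xi\}\geq1/4$. Hence $\E(\nu-d)\leq-\kappa^2/32+o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lattice}}

Let $y$ be a subgradient of $\psi$ at $\one$. Then $y\cdot a\leq\psi(a)$ on $\R_+^n$, and $\sum y_i=\psi(\one)=n+\delta$ with $\delta\geq0$. Write
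\[
y=\Big(1+\frac\delta n\Big)\one+u,\qquad\sum u_i=0 .
\]
If $u=0$, then $\psi(a)\geq|a|$. Since we have a counterexample, $u\neq0$. We use the notation of the previous subsection, and note that $A\subset Q(d)$. We will prove that $\sigma=o(\sqrt c)$. Lemma~\ref{lemma:tilted}(iii) then gives $\#A<N(d)$, which is the desired contradiction.

\medskip\noindent\emph{Step 1: $\|u\|\to0$ and $\delta\to0$.}
Let $\varepsilon=\#(S(d)\setminus A)/N(d)$, which tends to $0$ by Proposition~\ref{prop:concentration}. Put $\ell=\lfloor c\sqrt\varepsilon\rfloor+1=o(c)$. By \eqref{eq:binomials}, the lengths $d-\ell<j\leq d$ eventually account for at least $\ell N(d)/(2c)$ points. So for one of these lengths $j$, the set $A$ misses a fraction at most $2\sqrt\varepsilon$ of the points of length $j$. As $y\cdot\alpha\leq d$ on $A$, we obtain
\[
\Prob(X_j>b)=o(1),\qquad\text{where } b=d-j-\delta j/n\leq\ell .
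\]
By \eqref{eq:moments} and the Cauchy--Schwarz inequality, the event $X_j>b$ contributes $o(\sigma)$ to $\E|X_j|$. Thus $\kappa^3\sigma/6\leq\E(X_j)_+\leq\ell+o(\sigma)$, which gives $\sigma=o(c)$, that is, $\|u\|\to0$. If $b<0$, then $0=\E X_j\leq(1-o(1))b+o(\sigma)$. So $|b|=o(c)$ in all cases, and $\delta=n(d-j-b)/j\to0$.

\medskip\noindent\emph{Step 2: the number $F$ of points of $A$ with $\alpha_n=0$ is at most $(1+o(1))N(d)/c$.}
Fix $\eta>0$ and let $k=\lfloor\eta c\rfloor$. For each such point $\alpha$, the half-line $\alpha+\N e_n$ contains at least $k/(1+\|u\|)-1$ points of $Q(d+k)\setminus Q(d)$. These half-lines are disjoint. We know that $\#Q(d)\geq\#A=N(d)$, and Lemma~\ref{lemma:tilted}(i) applies with $d+k$ in place of $d$. Therefore
\[
(1-o(1))\eta cF\leq(e^\eta-1+o(1))N(d).
\]
The claim follows by letting $\eta\to0$.

\medskip\noindent\emph{Step 3: $\sigma=o(\sqrt c)$.}
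For $\alpha\in A$ we have $\psi(\alpha+\one)\leq d+n+\delta$, so $A\subset B(d+\delta)$. We may assume $\delta<1/2$. The inequality \eqref{eq:star} with $s=d+\delta$ then gives
\[
\frac{d+n}{n+1}\big(N(d)-F\big)+\frac12\sum_{\alpha\in A}(|\alpha|-d)_+\leq\frac{d}{n+1}N(d)+\delta N(d).
\]
By Steps 1 and 2,
\[
\frac12\sum_{\alpha\in A}(|\alpha|-d)_+\leq\delta N(d)+\frac{n}{n+1}\big((c+1)F-N(d)\big)\leq o(N(d)).
\]
Fix $\eta>0$ and let $k=\lceil\eta\sqrt c\rceil$. Separating the lengths up to $d+k$ from the larger ones,
\[
\#(A\setminus S(d))\leq kN'(d+k)+\frac1k\sum_{\alpha\in A}(|\alpha|-d)_+\leq(\eta+o(1))\frac{N(d)}{\sqrt c}.
\]
Since $\eta$ is arbitrary, we conclude that
\[
\#(S(d)\setminus Q(d))\leq\#(S(d)\setminus A)=\#(A\setminus S(d))=o(\sqrt c)\,N'(d).
\]
Lemma~\ref{lemma:tilted}(ii) now gives $\sigma=o(\sqrt c)$, and the proof is complete.\qed

\section{Application to holomorphic functions of polynomial growth}\label{se:applications}

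We treat rigidity first, since it is needed for the equality case of the dimension estimate.

\subsection{Separation of jets and rigidity}\label{sse:rigidity}

\begin{theorem}\label{thm:jets}
If $\OO_d(M)$ separates $d$-jets at some point, for some integer $d\geq1$, then $M$ is holomorphically isometric to $\C^n$.
\end{theorem}

\begin{proof}
Choose $V\subset\OO_d(M)$ containing $1$ and mapping isomorphically onto the $d$-jets at the given point. The same then holds at a general point. So $\Gamma(V)=S(d)$, and the gauge of $V$ is $\psi(a)=|a|$.

Fix a rational $\eta>0$ with $(N(d)+1)d\eta<1$. Proposition~\ref{prop:extension} and Lemma~\ref{lemma:adjdegree} provide moderate holomorphic $n$-forms $\omega_0,\omega_1,\dots,\omega_n$ with exponents $0,e_1,\dots,e_n$, such that $\deg\omega_0\leq\eta$ and $\deg\omega_i\leq1+\eta$. The meromorphic functions $h_i=\omega_i/\omega_0$ are local coordinates at $x$. For $\beta\in S(d)$, the tensors $h^\beta\omega_0^d$ are thus independent holomorphic sections of $K_M^{\otimes d}$, of degree at most $|\beta|+d\eta$.

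Let $f\in\OO_d(M)$, and suppose that $f\omega_0^d$ is not in their span. Adding it, we get a space $V'$ of dimension $N(d)+1$. Its exponents are distinct points of $\N^n$, so Proposition~\ref{prop:wronskian} gives
\[
\sum_{\beta\in S(d)}|\beta|+d+1\leq w(V')\leq\sum_{\beta\in S(d)}|\beta|+d+(N(d)+1)d\eta .
\]
This contradicts the choice of $\eta$. Hence $\OO_d(M)$ is contained in the span of the $h^\beta$, and equal to it for dimension reasons.

In particular each $h_i$ is holomorphic and $h_i^d\in\OO_d(M)$, so $h_i\in\OO_1(M)$. The constant $1$ and the real and imaginary parts of the $h_i$ are $2n+1$ independent harmonic functions of at most linear growth. A complete manifold of real dimension $2n$ and nonnegative Ricci curvature with that many such functions is isometric to $\R^{2n}$ \cite{Li,CCM}. The complex structure is parallel, so $M$ is holomorphically isometric to $\C^n$.
\end{proof}

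\subsection{The sharp dimension estimate}\label{sse:main}

\begin{theorem}\label{thm:main}
Let $C_0$ be the constant of Theorem~\ref{thm:lattice}, and let $d\geq C_0n$ be an integer. Then $\dim\OO_d(M)\leq\binom{n+d}{n}$, with equality if and only if $M$ is holomorphically isometric to $\C^n$.
\end{theorem}

\begin{proof}
Suppose that $\dim\OO_d(M)\geq N(d)$, and choose a subspace $V$ of dimension $N(d)$ containing $1$. By Lemma~\ref{lemma:rank}, it separates $1$-jets at a general point, and $A=\Gamma(V)$ satisfies $\sum_{\alpha\in A}|\alpha|\leq dN(d)$. By Theorem~\ref{thm:admissible}, the gauge $\psi$ of $V$ is admissible. Theorem~\ref{thm:lattice} gives $|\alpha|\leq\psi(\alpha)\leq d$ on $A$, so that $A=S(d)$. This means that $V$ separates $d$-jets at $x$. By Theorem~\ref{thm:jets}, $M$ is holomorphically isometric to $\C^n$, where the dimension is exactly $N(d)$.
\end{proof}

\begin{remark}
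The first term of \eqref{eq:star} ignores the face $\beta_n=0$, which carries a fraction $n/(n+d)$ of $S(d)$. This fraction is small only when $d/n$ is large, which is one reason why our argument stops at a linear threshold.
\end{remark}

\begin{question}
Does \eqref{eq:yau} hold under nonnegative Ricci curvature for the integers $2\leq d<C_0n$?
\end{question}

\appendix

\section{Construction of the degree}\label{app:degree}

We prove Proposition~\ref{prop:degree}. Let $B_R$ be the ball of radius $R$ around the base point, and let $\|g\|_{p,R}$ be the $L^p$ mean of $g$ over $B_R$. Here $C$ denotes constants depending only on $n$.

Nonnegative Ricci curvature implies volume doubling and a scale-invariant Poincar\'e inequality. As a consequence, there are constants $a\geq2$ and $0<p\leq1$, depending only on $n$, such that for all $R>0$:
\begin{align}
\|g\|_{p,R}&\leq C\inf_{B_R}g&&\text{if $g\geq0$ is superharmonic on $B_{aR}$},\label{eq:harnack}\\
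\sup_{B_{R/a}}g&\leq C\|g\|_{p,R}&&\text{if $g\geq0$ is subharmonic on $B_R$}.\label{eq:meanvalue}
\end{align}
These are the weak Harnack and mean value inequalities; see \cite{LS}, \cite{SC} and \cite[Chapter 8]{BB}. In this appendix, logarithms are taken in base $a$.

The bundles $\Omega_M^{\otimes w}$ have nonpositive mean curvature. The Bochner formula thus gives $\Delta|\tau|^2\geq2|\nabla\tau|^2$ for every holomorphic tensor $\tau$, and shows that $\log(|\tau|^2+\varepsilon)$ is subharmonic for $\varepsilon>0$. For $\tau\neq0$, put
\[
m_\tau(s)=\log\sup_{B_{a^s}}|\tau| .
\]

Fix a non-principal ultrafilter $\mathfrak U$ on $\N$. For a continuous function $m$ with $m(s)=O(1+s)$, set
\[
\Lambda(m)=\lim_{T\to\mathfrak U}\frac2{T^2}\int_0^Tm(s)\,\dd s .
\]
The functional $\Lambda$ is linear, monotone and invariant under translations of $s$. It vanishes on bounded functions, and $\Lambda(s)=1$. For a non-zero holomorphic tensor $\tau$ of polynomial growth, define $\deg\tau=\Lambda(m_\tau)$. This number is nonnegative, since $m_\tau$ is nondecreasing. Clearly it satisfies (ii), the inequality for sums, and $\deg(\rho\otimes\tau)\leq\deg\rho+\deg\tau$.

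\medskip\noindent\emph{Products and quotients.}
Let $\rho,\tau$ be non-zero holomorphic tensors such that $\tau$ and $\rho\otimes\tau$ have polynomial growth. The function $g=m_\tau(s+1)-\log|\tau|$ is nonnegative and superharmonic on $B_{a^{s+1}}$. Applying \eqref{eq:harnack} to its regularizations, and then Fatou's lemma, we get
\[
\|g\|_{p,a^s}\leq C\big(m_\tau(s+1)-m_\tau(s)\big).
\]
On $B_{a^s}$, the subharmonic function $\big(\log|\rho|-m_{\rho\otimes\tau}(s)+m_\tau(s+1)\big)_+$ is at most $g$. So \eqref{eq:meanvalue} gives
\[
m_\rho(s-1)\leq m_{\rho\otimes\tau}(s)-m_\tau(s+1)+C\big(m_\tau(s+1)-m_\tau(s)\big).
\]
Hence $\rho$ has polynomial growth. Applying $\Lambda$, we obtain $\deg(\rho\otimes\tau)=\deg\rho+\deg\tau$.

We can therefore extend the degree to moderate tensors by $\deg\rho=\deg(\rho\otimes\tau)-\deg\tau$, independently of the choice of $\tau$. This extension satisfies (i). It satisfies (iv) because we have just seen that a moderate holomorphic tensor has polynomial growth.

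\medskip\noindent\emph{Differentials.}
Let $h\in\KK$ be non-constant. Write $\rho=h\tau$, with $\rho,\tau$ non-zero, holomorphic and of polynomial growth. The tensor
\[
\chi=\dd h\otimes\tau\otimes\tau=\nabla\rho\otimes\tau-\nabla\tau\otimes\rho
\]
is both meromorphic and smooth, hence holomorphic. Integrating the Bochner inequality against the square of a cut-off function, and using volume doubling, gives $\|\nabla\tau\|_{2,R}\leq CR^{-1}\sup_{B_{aR}}|\tau|$. The same holds for $\rho$. By \eqref{eq:meanvalue} applied to $|\chi|$,
\[
m_\chi(s-1)\leq m_\rho(s+1)+m_\tau(s+1)-s+C .
\]
So $\dd h$ is moderate, and $\deg\dd h+2\deg\tau\leq\deg\rho+\deg\tau-1$. This is (iii).\qed

\section{The shifting lemma}\label{app:shift}

We prove Lemma~\ref{lemma:shift}. The plan is to dominate $v$ by removing or adding whole units in blocks of coordinates, and to check that this hardly changes the number of available points. We may assume $\varepsilon<1$, and we put $\mu=J/(n+1)$. It is convenient to reverse the order of the coordinates, so that $\preceq$ compares initial sums. Put $h(m)=v_1+\dots+v_m$.

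\medskip\noindent\emph{Blocks.}
Partition $\{1,\dots,n\}$ into consecutive intervals $I_1,\dots,I_q$ of sizes $n_1,\dots,n_q$ as follows. If $n\leq2$, use singletons. Otherwise, let $a\geq1$ be the largest integer with $n\geq2(2^a-1)+2^{a-1}$, and use the sizes
\[
1,\ 2,\ \dots,\ 2^{a-1},\quad n-2(2^a-1),\quad2^{a-1},\ \dots,\ 2,\ 1 .
\]
Then $n_1=n_q=1$, consecutive sizes differ by a factor at most $6$, and $\sum_{n_l\geq L}1/n_l\leq5/L$ for all $L\geq1$.

Set $K_0=0$ and $K_q=\lceil h(n)\rceil$. For $0<l<q$, set $K_l=\lceil\max_{I_l\cup I_{l+1}}h\rceil$. Let $k_l=K_l-K_{l-1}$. Then $|k_l|$ is at most $1$ plus the sum of the $|v_i|$ over $I_{l-1}\cup I_l\cup I_{l+1}$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:energy}
\sum_l\frac{k_l^2}{n_l}\leq R_1^2\coloneqq10+78R^2,\qquad\sum_l\frac{|k_l|}{n_l}\leq3R_1,\qquad\Big|\sum_lk_l\Big|\leq R+1 .
\end{equation}

Call $\beta\in\N^n$ a \emph{shift} of $\alpha$ if, for each $l$, it is obtained from $\alpha$ by removing $k_l$ units from the block $I_l$ when $k_l\geq0$, and by adding $-k_l$ units to it when $k_l<0$. For $m\in I_l$, the sum $\sum_{i\leq m}(\alpha_i-\beta_i)$ then lies between $K_{l-1}$ and $K_l$, and equals $K_l$ if $n_l=1$. In all cases it is at least $h(m)$. So $\beta+v\preceq\alpha$ and $|\beta|\geq|\alpha|-R-1$. Thus $G^v$ contains all the shifts of points of $G$.

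\medskip\noindent\emph{Counting shifts.}
For $b\in\N^q$, let $\mathcal A_b$ be the set of points whose coordinates in $I_l$ add up to $b_l$, for each $l$. Then
\[
\#\mathcal A_b=\prod_l\binom{b_l+n_l-1}{n_l-1}.
\]
Removing a uniformly chosen unit from a uniform weak composition of a positive integer produces a uniform weak composition of the preceding integer. Iterate this in each block, reading it backwards when $k_l<0$. If $b-k\in\N^q$, we get a coupling of the uniform laws on $\mathcal A_b$ and $\mathcal A_{b-k}$ in which the second point is a shift of the first. Hence
\[
\#(G^v\cap\mathcal A_{b-k})\geq\varrho(b)\,\#(G\cap\mathcal A_b),\qquad\varrho(b)=\frac{\#\mathcal A_{b-k}}{\#\mathcal A_b}.
\]
Put $\varrho(b)=0$ if $b-k\notin\N^q$. Let $\alpha$ be uniform on $S(J)$, with block sums $b$. It is now enough to show that $\varrho(b)\geq1-\varepsilon/2$ with probability at least $1-\varepsilon/2$, once $\mu$ is large in terms of $R$ and $\varepsilon$.

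\medskip\noindent\emph{Estimate of the ratio.}
Assume $\mu\geq R_1$, and put $x_l=(b_l-k_l)/(\mu n_l)$. By \eqref{eq:variance} and \eqref{eq:energy},
\begin{equation}\label{eq:blocks}
\E(x_l-1)^2\leq\frac3{n_l},\qquad\E\Big|\sum_lk_l(x_l-1)\Big|\leq3R_1 .
\end{equation}
Let $0<\eta\leq1/2$. Chebyshev's inequality gives $\Prob(x_l<\eta)\leq12/n_l$. A given coordinate of $\alpha$ takes each value with probability at most $n/(n+J)\leq1/\mu$, so we also have
\[
\Prob(x_l<\eta)\leq\eta n_l+(R_1n_l+1)/\mu .
\]
Use the first bound for the blocks of size at least $480/\varepsilon$, and the second for the others, whose number is bounded in terms of $\varepsilon$. For $\eta=\eta(\varepsilon)$ small and $\mu$ large, we find that all $x_l$ are at least $\eta$ with probability at least $1-\varepsilon/4$.

On this event, write each ratio of binomial coefficients as a product of $|k_l|$ consecutive ratios. For either sign of $k_l$, this gives
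\[
-\log\varrho(b)\leq\sum_lk_l\log\Big(1+\frac{n_l-1}{b_l-k_l}\Big).
\]
Let $f(x)=\log(1+1/(\mu x))$. The logarithm in the $l$-th term differs from $f(x_l)$ by at most $1/(\mu\eta n_l)$. Moreover $f(1)$ and $|f'(1)|$ are at most $1/\mu$, and $|f''|\leq2/(\mu\eta^3)$ on $[\eta,\infty)$. Taylor's formula at $1$ yields
\[
-\log\varrho(b)\leq\frac1\mu\Big[\Big|\sum_lk_l\Big|+\Big|\sum_lk_l(x_l-1)\Big|+\eta^{-3}\sum_l|k_l|\Big((x_l-1)^2+\frac1{n_l}\Big)\Big].
\]
By \eqref{eq:energy} and \eqref{eq:blocks}, the expectation of the bracket is bounded in terms of $R$ and $\eta$. For $\mu$ large, Markov's inequality shows that the right-hand side exceeds $\varepsilon/2$ with probability at most $\varepsilon/4$. This proves the lemma.\qed

\end{document}
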